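# Abhyankar's conjecture for linear algebraic groups and for restricted Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a smooth affine curve over an algebraically closed field $k$ of characteristic $p>0$. For $k\ne\overline{\mathbb F}_p$ we determine all Galois groups of iterative differential equations without singularities on $U$. This proves the differential Abhyankar conjecture of Matzat and van der Put over every such field. Over $\overline{\mathbb F}_p$, where the conjecture is known to fail, we find the exact answer for the affine line. We also prove Otabe's purely inseparable Abhyankar conjecture for all group schemes of height one, on every affine curve and in every characteristic, without using the classification of simple Lie algebras.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $U=X\setminus Z$. Here $X$ is a smooth connected projective curve of genus $g$ and $p$-rank $\gamma$, and $Z$ consists of $n\ge1$ points. Put $R=\mathcal O(U)$ and $K=k(U)$.

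Linear algebraic groups are smooth but need not be connected. For such a group $G$, let $p(G)$ be the closed normal subgroup generated by the elements of $p$-power order.

Raynaud [Ra] and Harbater [Ha] proved Abhyankar's conjecture: a finite group $\Gamma$ is the group of a connected étale Galois cover of $U$ if and only if $\Gamma/p(\Gamma)$ can be generated by $2g+n-1$ elements.

Maurischat [Ma] determined which infinitesimal group schemes are iterative differential Galois groups over a given field. Over $K$ no nontrivial one is. The inverse problem for group schemes on $U$ therefore takes two forms: one for smooth groups and differential equations, and one for infinitesimal groups and torsors.

### 1.1. Linear algebraic groups

Let $\Pi(U)$ be the Tannakian fundamental group of the stratified bundles on $U$. We say that $G$ *occurs over* $U$ if it is a quotient of $\Pi(U)$. Equivalently, $G$ is the Galois group of an iterative differential module over $K$ whose singularities lie in $Z$. The *differential Abhyankar conjecture* [MP] asserts that $G$ occurs if and only if $G/p(G)$ does.

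The following was known; see van der Put [P] for an account.

- Every $G$ occurs if one may enlarge $Z$ [MP].
- The conjecture holds for finite groups, and for connected groups ([MP], and [Rö, Theorem 9.12]).
- It fails on $\mathbb A^1$ over $\overline{\mathbb F}_p$, for an extension of $\mathbb Z/p$ by a torus ([Rö, Theorem 9.1] for $p=2$, and [P] in general).
- For $p(G)=1$, the commutative case is settled, and [P] gives sufficient conditions in the noncommutative case.

Three problems are left open in [P]: the conjecture for general nonconnected groups, the classification of the occurring groups with $p(G)=1$, and the classification over $\mathbb A^1$. We solve all three for $k\neq\overline{\mathbb F}_p$, and the third for every $k$.

**Theorem A.** *Suppose $k\ne\overline{\mathbb F}_p$. Let $G$ be a linear algebraic group and $\Gamma=G/G^\circ$.*

1. *If $2g-2+n>0$, then $G$ occurs over $U$ if and only if $\Gamma/p(\Gamma)$ can be generated by $2g+n-1$ elements.*
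2. *$G$ occurs over $\mathbb G_m$ if and only if $G/p(G)$ is commutative with cyclic component group.*
3. *$G$ occurs over $\mathbb A^1$ if and only if $G=p(G)$.*

*In particular, the differential Abhyankar conjecture holds over $k$ for all $G$ and $U$.*

Write $\Xi(G)=\operatorname{Hom}(G^\circ,\mathbb G_m)\otimes\mathbb Q$. This is a $\mathbb Q[\Gamma]$-module.

**Theorem B.** *Suppose $k=\overline{\mathbb F}_p$. Then $G$ occurs over $\mathbb A^1$ if and only if $\Gamma=p(\Gamma)$ and there is no nonzero submodule of $\Xi(G)$ on which $\Gamma$ acts through a (possibly trivial) $p$-group.*

### 1.2. Infinitesimal group schemes

Otabe's conjecture [O1, Question 3.3] asserts that an infinitesimal group scheme $G$ is a quotient of Nori's fundamental group scheme $\pi^N(U)$ if and only if $\operatorname{Hom}(G,\mathbb G_m)$ embeds in $(\mathbb Q_p/\mathbb Z_p)^{\gamma+n-1}$.

The condition is necessary [O1, Proposition 3.1]. Sufficiency was known for solvable groups [O2] and for Frobenius kernels of simply connected semisimple groups (see [O1]). Otabe, Tonini and Zhang [OTZ] proved it for nonabelian simple group schemes over $\mathbb A^1$ when $p>5$, using the classification of simple Lie algebras.

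**Theorem C.** *Let $G$ be a finite group scheme of height one, corresponding to an arbitrary finite-dimensional restricted Lie algebra. Then $G$ is a quotient of $\pi^N(U)$ if and only if*
$$\dim_{\mathbb F_p}\operatorname{Hom}(G,\mathbb G_m)\le\gamma+n-1 .$$

In particular, every nonabelian simple infinitesimal group scheme is a quotient of $\pi^N(\mathbb A^1)$. This includes $p=2,3$, where no classification is available. Otabe's theorem on solvable kernels [O2, Theorem 4.30] then gives the conjecture over $\mathbb A^1$ for every extension of a height one group by a solvable infinitesimal group.

We do not prove Otabe's conjecture in arbitrary height. Also, for curves over $\overline{\mathbb F}_p$ other than $\mathbb A^1$, we only reduce the problem of §1.1 to one about finite covers (Theorem 3.1 and Proposition 4.2).

Sections 2–4 prove Theorems A and B. Sections 5–7 are independent of them and prove Theorem C.

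## 2. Split embedding problems

**Theorem 2.1.** *Let $G=N\rtimes Q$ be a linear algebraic group, where $N$ is smooth and connected and has no nontrivial character. Every quotient map $\Pi(U)\to Q$ lifts to a quotient map $\Pi(U)\to G$.*

As in [MP] and [Rö], we work with Frobenius-divided objects. Fix a base point $u\in U(k)$ with local parameter $t$, and put $U_i=\operatorname{Spec}R^{p^i}$. The image of $u$ in $U_i$ is again written $u$.

By Katz's theorem [Gi, Theorem 1.3] and Tannaka duality, a homomorphism $\varphi:\Pi(U)\to G$ amounts to a *system*. This consists of $G$-torsors $P_i$ on $U_i$, each with a $k$-point over $u$, and pointed isomorphisms
$$\sigma_i:P_{i+1}\times_{U_{i+1}}U_i\longrightarrow P_i\qquad(i\ge0).$$

The map $R^{p^i}\to k[[t]]/(t^{p^i})$ factors through evaluation at $u$. So the marked point of $P_i$ gives a section of $P_0$ modulo $t^{p^i}$, which depends only on $\sigma_0,\dots,\sigma_{i-1}$. These sections are compatible and define the *formal solution* $y\in P_0(k[[t]])$.

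**Lemma 2.2.** *$\varphi$ is a quotient map if and only if $y^*:\mathcal O(P_0)\to k[[t]]$ is injective.*

*Proof.* If $\varphi$ factors through a proper closed subgroup scheme, then $y$ factors through the corresponding reduction of $P_0$, which is a proper closed subscheme.

For the converse, note that $\mathcal O(P_0)$ is the union of the stratified bundles attached to the finite-dimensional subrepresentations of $\mathcal O(G)$. The map $y^*$ sends $\mathcal O(P_i)$ into $k[[t^{p^i}]]$ for every $i$, so it commutes with differential operators. Its kernel therefore corresponds to a $\Pi(U)$-stable subspace of $\mathcal O(G)$ consisting of functions that vanish at $1$. If $\varphi$ is a quotient map, this subspace is stable under all translations, so it is zero. ∎

**Lemma 2.3.** *Let $\mathcal N$ be the group scheme on $U$ obtained by twisting $N$ by a $G$-torsor. The sections $\nu\in\mathcal N(U)$ with $\nu(u)=1$ are Zariski dense in $\mathcal N_K$.*

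*Proof.* Since $G$ is smooth, $\mathcal N_K$ becomes isomorphic to $N$ over a separable extension of $K$. Its geometric unipotent radical therefore descends to $K$. This radical is $K$-split, since splitness is insensitive to separable extension [CGP, Theorem B.3.4].

The quotient by the radical is semisimple. It is quasi-split, because $K$ is a $C_1$ field (Steinberg's theorem, in the form [BSp, 8.6]). Take the unipotent radicals of two opposite Borel $K$-subgroups. Their preimages in $\mathcal N_K$ are split unipotent groups, hence affine spaces, and they generate $\mathcal N_K$. A sufficiently long product of them gives a dominant $K$-morphism $\mu:\mathbb A^d_K\to\mathcal N_K$ with $\mu(0)=1$.

Choose finitely many generators of the $R$-algebra $\mathcal O(\mathcal N)$ that vanish on the unit section. They pull back under $\mu$ to polynomials without constant term. For a suitable $0\neq a\in R$, these polynomials map $(aR)^d$ into the maximal ideal of $u$ in $R$. Thus $\mu((aR)^d)$ is a dense set of sections of the required kind. ∎

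*Proof of Theorem 2.1.* Start with the system obtained from $\Pi(U)\to Q\subset G$. We keep the torsors $P_i$ and change the isomorphisms.

Let $\mathcal N_m$ be the twist of $N$ by $P_m$. It acts on $P_m$ by $G$-torsor automorphisms, simply transitively on the fibres of $P_m\to P_m/N$. For $\nu\in\mathcal N_m(U_m)$ with $\nu(u)=1$, replace $\sigma_{m-1}$ by $\sigma_{m-1}\circ\nu$. Call this a *modification at level $m$*. It does not change the induced $Q$-system. It replaces $y$ by $\nu y$, and $\nu y\equiv y\pmod{t^{p^m}}$.

We claim that for any $0\ne f\in\mathcal O(P_0)$ and any $m\geq 1$, some modification at level $m$ has $f(\nu y)\neq0$. By Lemma 2.2 for $Q$, the map $\mathcal O(P_0/N)\to k((t))$ is injective. By flatness, $f$ is nonzero on the fibre of $P_0\to P_0/N$ over this $k((t))$-point. The orbit map $\nu\mapsto\nu y$ identifies that fibre with $(\mathcal N_m)_{k((t))}$. By Lemma 2.3, applied to $U_m$, the permitted $\nu$ are dense there. This proves the claim.

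Let $E\subset\mathcal O(P_0)$ be a finite-dimensional $k$-subspace. For large $m$, the maps $E\to k[[t]]$ and $E\to k[[t]]/(t^{p^m})$ have the same kernel. A modification at such a level cannot enlarge this kernel. If the kernel is nonzero, the claim gives a modification that makes it smaller. So finitely many modifications, at arbitrarily high levels, make $y^*$ injective on $E$.

Do this successively for finite-dimensional spaces $E_1\subset E_2\subset\cdots$ exhausting $\mathcal O(P_0)$. Use strictly increasing levels $m$, so large that each injectivity already achieved holds modulo $t^{p^m}$. Each $\sigma_i$ changes at most once, so there is a limit system. Its map $y^*$ is injective on every $E_j$, and Lemma 2.2 finishes the proof. ∎

## 3. Reduction to rank one

The group of components of $\Pi(U)$ is $\pi_1^{\text{ét}}(U)$ [dS]. For a connected étale Galois cover $f:V\to U$ with group $\Gamma$, there is an exact sequence
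$$1\to\Pi(V)\to\Pi(U)\to\Gamma\to1,$$
because stratified bundles on $V$ are the same as stratified $f_*\mathcal O_V$-modules on $U$. Let $\operatorname{Pic}^{\rm str}(V)=\operatorname{Hom}(\Pi(V),\mathbb G_m)$ be the $\Gamma$-module of rank one stratified bundles on $V$.

**Theorem 3.1.** *Over any $k$, the group $G$ occurs over $U$ if and only if there is a connected étale Galois cover $V\to U$ with group $\Gamma=G/G^\circ$ such that the $\mathbb Q[\Gamma]$-module $\Xi(G)$ embeds in $\operatorname{Pic}^{\rm str}(V)\otimes\mathbb Q$.*

*Proof.* A quotient map $\Pi(U)\to G$ determines a cover $V$ and a quotient map $\Pi(V)\to G^\circ$. Pulling back characters gives the embedding.

Conversely, suppose $V$ is given. Let $N$ be generated by the unipotent radical and the derived group of $G^\circ$. It has no nontrivial character, and $G^\circ/N$ is a torus.

Let $S$ be a maximal torus of $G$. Its normalizer meets every component of $G$. Every algebraic group over $k$ has a finite subgroup meeting all its components ([BS, Lemme 5.11], [Br]). So $N_G(S)$ contains a finite subgroup $\Gamma'$ that surjects onto $\Gamma$. Choose $\Gamma'$ minimal.

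By Maschke's theorem there is a $\Gamma'$-stable subtorus $T\subset S$ mapping isogenously onto $G^\circ/N$. Multiplication is then a quotient map
$$N\rtimes(T\rtimes\Gamma')\longrightarrow G.$$
By Theorem 2.1, it suffices to show that $T\rtimes\Gamma'$ occurs.

The group $\pi_1^{\text{ét}}(U)$ has cohomological dimension at most one [Se], so it is projective. Its map to $\Gamma$ therefore lifts to $\Gamma'$, and the lift is surjective by minimality. Let $V'\to V\to U$ be the corresponding cover. Pullback from $V$ to $V'$ has torsion kernel on rank one objects. Hence we have $\Gamma'$-equivariant maps
$$\operatorname{Hom}(T,\mathbb G_m)\otimes\mathbb Q\cong\Xi(G)\hookrightarrow\operatorname{Pic}^{\rm str}(V')\otimes\mathbb Q .$$
Since $\operatorname{Hom}(T,\mathbb G_m)$ is a finitely presented $\mathbb Z[\Gamma']$-module, a nonzero multiple of this map comes from an equivariant injection $\operatorname{Hom}(T,\mathbb G_m)\to\operatorname{Pic}^{\rm str}(V')$.

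This injection is a quotient map $\Pi(V')\to T$ that is equivariant for conjugation by $\Pi(U)$. Dividing $\Pi(U)$ by its kernel gives an extension $H$ of $\Gamma'$ by $T$ with the prescribed action. The class of $H$ in $H^2(\Gamma',T(k))$ is killed by $m=|\Gamma'|$. Consequently $H/T[m]\cong T\rtimes\Gamma'$. ∎

## 4. Proofs of Theorems A and B

Let $V\to U$ be a connected étale $\Gamma$-cover, with smooth completion $\overline V$. Let $J$ be the Jacobian of $\overline V$, and put $T_pJ=\varprojlim J(k)[p^i]$. Let $D$ be the group of degree zero divisors supported on $\overline V\setminus V$. The next computation is essentially contained in [MP] and [dS].

**Lemma 4.1.** *As $\mathbb Q[\Gamma]$-modules,*
$$\operatorname{Pic}^{\rm str}(V)\otimes\mathbb Q\cong (J(k)\otimes\mathbb Q)\oplus(T_pJ\otimes\mathbb Q)\oplus(D\otimes\mathbb Q_p/\mathbb Q).$$

*Proof.* A rank one stratified bundle is a sequence of line bundles $L_i$ with isomorphisms $L_i\cong L_{i+1}^{p}$. Extend each $L_i$ to a bundle $\overline L_i$ of degree zero on $\overline V$. The isomorphisms extend to $\overline L_i\cong\overline L_{i+1}^{\,p}(D_i)$ with $D_i\in D$. Put $\delta=\sum p^iD_i\in D\otimes\mathbb Z_p$.

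Replacing $\overline L_i$ by $\overline L_i(E_i)$ with $E_i\in D$ changes $D_i$ by $E_i-pE_{i+1}$, and so changes $\delta$ by $E_0$. We obtain a homomorphism $\operatorname{Pic}^{\rm str}(V)\to D\otimes\mathbb Z_p/\mathbb Z$. It is surjective because $J(k)$ is $p$-divisible.

If $\delta\in D$, then the divisors $E_i=-\sum_{j\ge i}p^{j-i}D_j$ lie in $D$ and make all $D_i$ zero. So the kernel is the image of $\operatorname{Pic}^{\rm str}(\overline V)=\varprojlim_pJ(k)$. This group injects: an object that is trivial on $V$ has $\overline L_i=\mathcal O(E_i)$ with $E_i=pE_{i+1}$, which forces $E_i=0$.

Finally, $\varprojlim_pJ(k)$ is an extension of $J(k)$ by $T_pJ$. Tensor with $\mathbb Q$ and use the semisimplicity of $\mathbb Q[\Gamma]$. ∎

**Proposition 4.2.** *An irreducible $\mathbb Q[\Gamma]$-module $W$ has multiplicity zero or infinity in $\operatorname{Pic}^{\rm str}(V)\otimes\mathbb Q$.*

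1. *If $k\ne\overline{\mathbb F}_p$, it appears if and only if*
$$h(W):=\dim W^\Gamma+(2g-2+n)\dim W+\sum_{z\in Z}\operatorname{Swan}_z(W)>0 .$$
2. *If $k=\overline{\mathbb F}_p$, it appears if and only if $H^1_c(U,M)\ne0$ for some composition factor $M$ of the reduction of $W$ modulo $p$.*

*Proof.* Let $e\in\mathbb Q[\Gamma]$ be the central idempotent of $W$. Rational representations of $\Gamma$ are self-dual, so $e$ kills a representation if and only if it kills the dual.

Both $\mathbb Q_p$ and $\mathbb Q_p/\mathbb Q$ have infinite dimension over $\mathbb Q$. So the last two summands in Lemma 4.1 contain $W$ with multiplicity zero or infinity.

(1) A nonzero abelian variety over $k\neq\overline{\mathbb F}_p$ has a group of $k$-points of infinite rank [FJ, Theorem 10.1]. Apply this to the image of the endomorphism $|\Gamma|e$ of $J$. It shows that $W$ appears, and then infinitely often, exactly when this image is nonzero or $e(D\otimes\mathbb Q)\neq0$.

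For $\ell\ne p$, the space $H^1(V,\mathbb Q_\ell)$ is an extension of $D\otimes\mathbb Q_\ell$ by $H^1(\overline V,\mathbb Q_\ell)$. So the condition is $H^1(U,W\otimes\mathbb Q_\ell)\neq0$. Since $U$ is affine, the Grothendieck–Ogg–Shafarevich formula shows that this space has dimension $h(W)$.

(2) Now $J(k)$ is torsion. The space $H^1_c(V,\mathbb Q_p)$ is an extension of the dual of $T_pJ\otimes\mathbb Q$ by the dual of $D\otimes\mathbb Q_p$. So $W$ appears if and only if $H^1_c(U,W\otimes\mathbb Q_p)\ne0$.

On finite $\mathbb Z_p[\Gamma]$-modules, the functor $H^1_c(U,-)$ is exact. Indeed, $H_c^0$ vanishes because $U$ is not proper, and $H^2_c$ vanishes because $X$ has $p$-cohomological dimension at most one. For a $\Gamma$-stable lattice $L\subset W\otimes\mathbb Q_p$, it follows that $H^1_c(U,L)$ is free over $\mathbb Z_p$ of rank
$$\dim H^1_c(U,L/pL)=\sum_M\dim H^1_c(U,M).$$
The sum runs over the composition factors of $L/pL$. ∎

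**Lemma 4.3.** *The group $G/p(G)$ has component group $\Gamma/p(\Gamma)$, its identity component is a torus, and $\Xi(G/p(G))=\Xi(G)^{p(\Gamma)}$.*

*Proof.* The elements of $p$-power order are the unipotent ones. By Jordan decomposition, $p(G)$ surjects onto $p(\Gamma)$. It also contains the group $N$ of §3. This gives the first two assertions and the inclusion $\Xi(G/p(G))\subset\Xi(G)^{p(\Gamma)}$.

Let $\chi$ be a $p(\Gamma)$-invariant character of $G^\circ$, and let $H\subset G$ be the preimage of $p(\Gamma)$. The character $\det\operatorname{Ind}_{G^\circ}^H\chi$ of $H$ extends $\chi^{|p(\Gamma)|}$. It kills all unipotent elements, hence $p(G)$. This gives the other inclusion. ∎

By Theorem 3.1 and Proposition 4.2, $G$ occurs if and only if there is a $\Gamma$-cover for which every irreducible constituent $W$ of $\Xi(G)$ appears. The Raynaud–Harbater theorem says when a $\Gamma$-cover exists.

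*Proof of Theorem A.* (1) Here $h(W)>0$ for every $W$ and every cover.

(2) A cover exists exactly when $\Gamma/p(\Gamma)$ is cyclic. We have $h(W)=0$ exactly when $W$ is nontrivial and tame. The tame fundamental group of $\mathbb G_m$ has order prime to $p$, so $W$ is tame exactly when $p(\Gamma)$ acts trivially on it. The remaining condition is therefore that $\Gamma$ act trivially on $\Xi(G)^{p(\Gamma)}$.

By Lemma 4.3, the two conditions say that the identity component of $G/p(G)$ is central with cyclic quotient. This is the stated condition.

(3) A cover exists exactly when $\Gamma=p(\Gamma)$. The trivial module has $h=0$. For nontrivial $W$ we have $h(W)=\operatorname{Swan}_\infty(W)-\dim W\ge0$.

Pull the cover back along $x\mapsto x^m$, with $m\ge2$ prime to $p$. It stays connected, because $\Gamma$ has no nontrivial quotient of order prime to $p$. Swan conductors are multiplied by $m$, so now $h(W)>0$ for every nontrivial $W$.

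Thus $G$ occurs exactly when $\Gamma=p(\Gamma)$ and $\Xi(G)^\Gamma=0$. By Lemma 4.3 this means $G=p(G)$. ∎

*Proof of Theorem B.* Again a cover exists exactly when $\Gamma=p(\Gamma)$. All composition factors of $W$ modulo $p$ are trivial if and only if $\Gamma$ acts on $W$ through a $p$-group. Since $H^1_c(\mathbb A^1,\mathbb F_p)=0$, such a $W$ never appears.

By Abhyankar's lemma, after a pullback as above we may assume that the inertia group $I$ at infinity is a $p$-group. Let $M$ be a nontrivial simple $\mathbb F_p[\Gamma]$-module. Then $M^\Gamma=0$ and $M^I\ne0$. For the inclusion $j:\mathbb A^1\to\mathbb P^1$, the sequence
$$0\to j_!M\to j_*M\to (M^I)_\infty\to0$$
gives an injection $M^I\to H^1_c(\mathbb A^1,M)$. So every other $W$ appears for this cover. ∎

## 5. Connections with zero $p$-curvature

We turn to Theorem C. From now on Lie algebras are finite-dimensional, and Lie algebras, subalgebras, ideals and modules are restricted. See [SF] for the basic theory.

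A *torus* is a commutative Lie algebra with bijective $p$-map. An element $h$ is *toral* if $h^{[p]}=h$. A *character* is a homomorphism to $\operatorname{Lie}\mathbb G_m$. We use the following fact.

**(F)** *If $\mathfrak t$ is a maximal torus of $\mathfrak g$, then $\mathfrak g$ is spanned by $\mathfrak t$ and the $p$-nilpotent elements.*

Indeed, if $x$ is a $\mathfrak t$-weight vector, then $x^{[p]}$ centralizes $\mathfrak t$. So the semisimple part of $x$ lies in $\mathfrak t$.

### 5.1. Reformulation

Choose a separating variable $t\in K$ and put $\partial=d/dt$. Let $A\in\mathfrak g_K=\mathfrak g\otimes K$. By Jacobson's formula, $(\partial+A)^p$ acts in every module as an element $\psi(A)\in\mathfrak g_K$, the $p$-curvature. Its formation commutes with homomorphisms. Call $A$ *flat* if $\psi(A)=0$, and *regular* if $A\,dt\in\mathfrak g\otimes\Omega^1(U)$.

For flat $A$, put $\nabla_A=\partial+\operatorname{ad}A$, and call the elements of its kernel *$A$-horizontal*. They form a restricted Lie algebra over $K^p$. By Cartier descent [Ka, Theorem 5.1], every $\nabla_A$-stable $K$-subspace is spanned by horizontal vectors, and horizontal vectors of a quotient lift to horizontal vectors.

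For $v\in\mathfrak g_K$, let $\operatorname{supp}v$ be the smallest $k$-subspace $W$ with $v\in W_K$. Let $\mathfrak m(A)$ be the subalgebra generated by $\operatorname{supp}A$.

Let $G$ have height one and Lie algebra $\mathfrak g$, and let $A$ be regular and flat. Taking horizontal sections of $d+A\,dt$ gives an exact tensor functor from $G$-modules to vector bundles on $U_1=\operatorname{Spec}R^p$. This is a $G$-torsor $P$ on $U_1$ whose pullback to $U$ is $G\times U$, with canonical connection $d+A\,dt$.

Suppose $P$ reduces to a subgroup $H$. The pullback of the reduction contains $(G\times U)_{\rm red}=1\times U$, so it equals $H\times U$. Hence $A\in(\operatorname{Lie}H)_K$. So if $\mathfrak m(A)=\mathfrak g$, then $G$ is a quotient of $\pi^N(U_1)$.

Every affine curve has the form $U_1$ for a curve $U$ with the same $\gamma$ and $n$. To prove Theorem C it therefore suffices to find a regular flat $A$ with $\mathfrak m(A)=\mathfrak g$, assuming that
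$$d:=\dim_{\mathbb F_p}\operatorname{Hom}(G,\mathbb G_m)\le\gamma+n-1.$$

Let $\mathfrak n$ be the common kernel of the characters of $\mathfrak g$. The quotient $\mathfrak g/\mathfrak n$ is a torus of dimension $d$. By (F), a maximal torus of $\mathfrak g$ surjects onto it. Surjections of tori split, so $\mathfrak g=\mathfrak n\rtimes\mathfrak e$ for a torus $\mathfrak e$.

The logarithmic forms that are regular on $U$ form the group $H^1_{\rm fppf}(U,\mu_p)\cong\mathbb F_p^{\gamma+n-1}$. Choose $\mathbb F_p$-independent such forms $\eta_1,\dots,\eta_d$ and a toral basis $h_1,\dots,h_d$ of $\mathfrak e$. Define $A_0$ by $A_0\,dt=\sum h_i\otimes\eta_i$. Then $A_0$ is regular and flat, and $\mathfrak m(A_0)=\mathfrak e$. We fix $\mathfrak e$ and $A_0$.

An *$\mathfrak e$-algebra* is a Lie algebra $\mathfrak n$ with a restricted action of $\mathfrak e$ by restricted derivations, so that $\mathfrak n\rtimes\mathfrak e$ is defined. Call it *admissible* if it has no nonzero $\mathfrak e$-invariant character. An invariant character extends to $\mathfrak n\rtimes\mathfrak e$ by zero on $\mathfrak e$. So the ideal $\mathfrak n\subset\mathfrak g$ above is admissible.

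### 5.2. Elementary moves

For an $\mathfrak e$-algebra $\mathfrak n$, let $\mathcal F(\mathfrak n)$ be the set of flat $A\in A_0+\mathfrak n_K$ such that
$$\mathfrak m(A)=\mathfrak m_A\rtimes\mathfrak e\quad\text{with }\mathfrak m_A\subset\mathfrak n\text{ admissible}.$$
For $y\in\mathfrak n_K$, write $\langle y\rangle$ for the $K$-span of $y,y^{[p]},y^{[p]^2},\dots$.

**Definition.** A subset $\mathcal S\subset\mathcal F(\mathfrak n)$ is *flexible* if it contains $A_0$ and has the following property. For every $A\in\mathcal S$ and every $A$-horizontal $y\in\mathfrak n_K$, there is $A'\in\mathcal S$ with
$$A'-A\in\langle y\rangle,\qquad \mathfrak m_{A'}\supset\mathfrak m_A,\qquad y\in(\mathfrak m_{A'})_K+\langle y^{[p]}\rangle.\tag{1}$$

**Lemma 5.1.** *Let $v_0,\dots,v_r\in\mathfrak g_K$, let $e_0<\dots<e_r$ be integers, and let $w\in R$ be nonconstant. For large $N$,*
$$\operatorname{supp}\Big(\sum_j w^{Ne_j}v_j\Big)=\sum_j\operatorname{supp}v_j .$$
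*In particular, if the $v_j$ are $A$-horizontal, their $K$-span contains an $A$-horizontal vector with support $\sum_j\operatorname{supp}v_j$.*

*Proof.* The coordinates of the $v_j$ span a finite-dimensional $k$-space $E\subset K$. The valuation at a pole of $w$ is bounded on $E\setminus\{0\}$. So the sum $\sum w^{Ne_j}E$ is direct for large $N$. A $k$-linear form that kills $\sum w^{Ne_j}v_j$ therefore kills every $v_j$. For the last assertion, take $N$ divisible by $p$. ∎

**Proposition 5.2.** *The regular elements of $\mathcal F(\mathfrak n)$ form a flexible set.*

*Proof.* Let $A$ and $y$ be given. If $y\in\langle y^{[p]}\rangle$, take $A'=A$. Otherwise put $y_j=y^{[p]^j}$, and let $y_0,\dots,y_r$ be a basis of $\langle y\rangle$. All $y_j$ are horizontal and $y\notin\langle y^{[p]}\rangle$, so
$$y_{r+1}=\sum_{j=1}^rc_j^py_j\qquad\text{with }c_j\in K.$$
The $y_j$ commute with each other and with $\partial+A$. Hence
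$$\psi\Big(A+\sum_jf_jy_j\Big)=\sum_j(\partial^{p-1}f_j)\,y_j+\sum_jf_j^p\,y_{j+1}.\tag{2}$$

*Step 1: a polynomial family of flat elements.* Define the Cartier operator by $C(\sum_{i<p}a_i^pt^i)=a_{p-1}$. It is additive and surjective, and it satisfies $\partial^{p-1}f=-(Cf)^p$ and $C(s^pf)=sCf$. The right side of (2) vanishes exactly when
$$Cf_0=0,\qquad f_{j-1}=Cf_j-c_jf_r\quad(1\le j\le r).$$
The recursion expresses all $f_j$ in terms of $f=f_r$. In particular
$$f_0=\sum_{i=a}^rC^i(b_if),$$
for some $a\geq0$ and elements $b_i\in K$ independent of $f$, with $b_a\ne0$.

Put $q=p^{r+1}$. For $b\ne0$ and $i\le r+1$, the kernel of $f\mapsto C^i(bf)$ is a $K^{p^i}$-hyperplane in $K$. It thus has codimension $q/p^i$ over $K^q$. Since
$$\sum_{i=a}^rq/p^{i+1}<q/p^a,$$
there is $f$ with $C^{i+1}(b_if)=0$ for all $i$, and $C^a(b_af)\ne0$.

Take $f_r=s^qf$ with $s\in K$. Then $f_0=\sum_i s^{q/p^i}C^i(b_if)$ and $Cf_0=0$. We obtain a family
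$$A(s)=A+\sum_{l=1}^{r+1}s^{p^l}B_l,\qquad B_l\in\langle y\rangle,$$
which is flat for every $s\in K$. Moreover, some $B_l$ has nonzero $y_0$-coefficient.

*Step 2: specialization.* Take $s=bw^N$, where $0\neq b\in R$ clears the poles of the $B_l\,dt$ on $U$ and $N$ is large. Then $A'=A(s)$ is regular. By Lemma 5.1, $\mathfrak m(A')$ contains $\mathfrak m(A)$ and all $\operatorname{supp}B_l$. So $\mathfrak m(A')=\mathfrak m'\rtimes\mathfrak e$ for some $\mathfrak m'\subset\mathfrak n$, and (1) holds with $\mathfrak m_{A'}=\mathfrak m'$.

*Step 3: $\mathfrak m'$ is admissible.* Let $\chi$ be an invariant character of $\mathfrak m'$, extended by zero on $\mathfrak e$. It vanishes on $\mathfrak m_A$, so $\chi(A)=0$. Put $\beta_l=\chi(B_l)$. Flatness of $\chi(A(s))$ gives
$$\sum_l s^{p^{l+1}}\beta_l^p+\sum_l s^{p^l}\partial^{p-1}\beta_l=0\qquad\text{for all }s\in K.$$
If some $\beta_l$ were nonzero, the largest such $l$ would give a nonzero leading term. Hence $\chi(A')=0$, and so $\chi=0$. ∎

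Theorem C now follows from the next statement.

**Theorem 5.3.** *If $\mathfrak n$ is admissible, every flexible subset of $\mathcal F(\mathfrak n)$ contains an $A$ with $\mathfrak m_A=\mathfrak n$.*

## 6. Three lemmas on restricted Lie algebras

**Lemma 6.1.** *Let $\mathfrak m$ and $\mathfrak b$ be subalgebras of a Lie algebra over any field of characteristic $p$. The largest $\operatorname{ad}\mathfrak b$-stable subspace $\mathfrak s$ of $\mathfrak m+\mathfrak b$ is a subalgebra containing $\mathfrak b$.*

*Proof.* Clearly $\mathfrak b\subset\mathfrak s$, so $\mathfrak s=(\mathfrak s\cap\mathfrak m)+\mathfrak b$. Hence $[\mathfrak s,\mathfrak s]\subset\mathfrak m+\mathfrak s=\mathfrak m+\mathfrak b$. Since $[\mathfrak s,\mathfrak s]$ is $\mathfrak b$-stable, it lies in $\mathfrak s$.

For $x\in\mathfrak s$, Jacobson's formula now gives $x^{[p]}\in\mathfrak m+\mathfrak b$. Also $[x^{[p]},\mathfrak b]=(\operatorname{ad}x)^p\mathfrak b\subset\mathfrak s$. By maximality $x^{[p]}\in\mathfrak s$. ∎

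**Lemma 6.2.** *An $\mathfrak e$-algebra that is not $p$-nilpotent contains a nonzero toral element centralized by $\mathfrak e$.*

*Proof.* The $\mathfrak e$-weight vectors span the algebra and are closed under brackets. By Jacobson's theorem on weakly closed sets of nilpotent operators, applied in a faithful module, some weight vector $x$ is not $p$-nilpotent. The commutative subalgebra generated by $x^{[p]}$ is centralized by $\mathfrak e$ and contains a nonzero torus. ∎

**Lemma 6.3.** *Suppose $\mathfrak n$ has no nonzero character. Let $\mathfrak m$ be a subalgebra of codimension $r>0$ that contains no nonzero ideal of $\mathfrak n$ and acts on $\mathfrak n/\mathfrak m$ with trace zero.*

1. *Every torus of $\mathfrak n$ has dimension at most $r$. A torus of dimension $r$ meets $\mathfrak m$ trivially.*
2. *If there is a torus of dimension $r$, then $\mathfrak m$ is not $p$-nilpotent.*

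*Proof.* Let $M\subset N$ be the corresponding height one groups, and put $O=\mathcal O(N/M)$. This is a local algebra of dimension $p^r$, with maximal ideal $I$. Write $f(0)$ for the residue of $f\in O$, so that $f^p=f(0)^p$. The algebra $\mathfrak n$ acts faithfully on $O$ by derivations. The pairing $(x,f)\mapsto(xf)(0)$ identifies $I/I^2$ with the dual of the $\mathfrak m$-module $\mathfrak n/\mathfrak m$.

(1) Let $\mathfrak t$ be a torus. Choose $\mathfrak t$-weight vectors $u_1,\dots,u_r\in O$ such that the $u_j-u_j(0)$ give a basis of $I/I^2$. They generate $O$, so their weights span $\mathfrak t^*$. Thus $\dim\mathfrak t\le r$.

If equality holds, $\mathfrak t$ has a basis $z_1,\dots,z_r$ with $z_ju_l=\delta_{jl}u_l$. If $u_j(0)=0$, then $z_j$ lies in $\mathfrak m$ and has trace $1$ on $I/I^2$, a contradiction. So all $u_j(0)$ are nonzero, which gives $\mathfrak t\cap\mathfrak m=0$.

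(2) Let $\dim\mathfrak t=r$, and normalize $u_j(0)=1$. Let $\Lambda\subset\mathfrak t^*$ be the $\mathbb F_p$-span of the weights of the $u_j$. The monomials in the $u_j$ give a basis $(u^\alpha)_{\alpha\in\Lambda}$ of $O$, where $u^\alpha$ has weight $\alpha$.

A vector $x\in\mathfrak n$ of weight $\alpha$ sends each $u_j$ to a multiple of $u^\alpha u_j$. So it acts as $u^\alpha\theta_x$ for some $\theta_x\in\mathfrak t$. Then $x-\theta_x$ lies in $\mathfrak m$, and it acts on $I/I^2\cong\mathfrak t^*$ by
$$\beta\longmapsto\beta(\theta_x)\,\alpha .$$

Suppose $\mathfrak m$ is $p$-nilpotent. By Engel's theorem, all sufficiently long products of these operators vanish. Start with a nonzero element of $\Lambda$ and apply operators for as long as the result can be kept nonzero. This produces $0\ne\beta\in\Lambda$ with $\beta(\theta_x)=0$ for all $x$ of nonzero weight. The line $ku^\beta$ is then $\mathfrak n$-stable and defines a nonzero character, a contradiction. ∎

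## 7. Proof of Theorem 5.3

Let $\mathcal S$ be flexible. We use induction on $\dim\mathfrak n$. The case $\mathfrak n=0$ is trivial.

### 7.1. Reduction to the simple case

Flexibility is inherited in three ways.

- If $\mathfrak a$ is an $\mathfrak e$-stable subalgebra, then $\mathcal S\cap(A_0+\mathfrak a_K)$ is flexible for $\mathfrak a$.
- If $\mathfrak a$ is an $\mathfrak e$-stable ideal, then the image of $\mathcal S$ is flexible for $\mathfrak n/\mathfrak a$, because horizontal vectors lift.
- If moreover some $A\in\mathcal S$ has $\mathfrak m_A=\mathfrak a$, then the image of $\{A\in\mathcal S:\mathfrak m_A\supset\mathfrak a\}$ is flexible for $\mathfrak n/\mathfrak a$.

Let $\mathfrak a$ be a minimal nonzero $\mathfrak e$-stable ideal. If it is noncommutative, then it is generated by $[\mathfrak a,\mathfrak a]$, so it has no nonzero character. If it is commutative, then $\mathfrak a^{[p]}$ is central in $\mathfrak n\rtimes\mathfrak e$. In that case either $\mathfrak a^{[p]}=0$, or $\mathfrak a$ is a central torus of $\mathfrak n\rtimes\mathfrak e$.

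Suppose $\mathfrak a$ is a central torus. Induction gives $A\in\mathcal S$ with $\mathfrak m_A+\mathfrak a=\mathfrak n$. Then $\mathfrak m_A$ is an ideal, and $\mathfrak n/\mathfrak m_A$ is a torus with trivial $\mathfrak e$-action. By admissibility this quotient is zero.

In the other cases $\mathfrak a$ is admissible. If $\mathfrak a\ne\mathfrak n$, apply induction first to $\mathfrak a$, and then to $\mathfrak n/\mathfrak a$ using the third property. This gives $\mathfrak m_A=\mathfrak n$.

If $\mathfrak a=\mathfrak n$ is commutative with zero $p$-map, Lemma 5.1 gives an $A_0$-horizontal $y$ with support $\mathfrak n$. One application of (1) finishes the proof.

We may therefore assume that $\mathfrak n$ is noncommutative and has no $\mathfrak e$-stable ideals other than $0$ and $\mathfrak n$. Then $\mathfrak n$ has zero centre and no nonzero character.

### 7.2. The main step

The next proof combines Fitting decompositions with a version of Winter's toral switching [W].

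**Proposition 7.1.** *Let $h_0\in\mathfrak n$ be a nonzero toral element centralized by $\mathfrak e$, and let $\mathfrak t$ be a maximal torus of $\mathfrak n$ containing $h_0$. There is $A\in\mathcal S$ with $\mathfrak n=\mathfrak m_A+\mathfrak t$.*

*Proof.* A bar denotes extension of scalars to an algebraic closure $\overline K$. For a toral $h\in\overline{\mathfrak n}$ and $i\in\mathbb F_p$, let $\mathfrak n_i(h)\subset\overline{\mathfrak n}$ be the $i$-eigenspace of $\operatorname{ad}h$. For $A\in\mathcal S$, let $\mathfrak s_A$ be the largest $\mathfrak t$-stable subspace of $\mathfrak m_A+\mathfrak t$. It is a subalgebra by Lemma 6.1, and its formation commutes with extension of scalars.

Define a *state* to be a triple $(A,\mathfrak c,h)$ consisting of $A\in\mathcal S$, a subalgebra $\mathfrak c\subset\overline{\mathfrak n}$ and a toral element $h\in\mathfrak c$, subject to three conditions.

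- **(a)** Each $\mathfrak c_i=\mathfrak c\cap\mathfrak n_i(h)$ is spanned by $A$-horizontal elements of $\mathfrak n_K$.
- **(b)** $\overline{\mathfrak n}=\mathfrak c+\overline{\mathfrak s}_A$.
- **(c)** $\mathfrak n_0(h)\subset\overline{\mathfrak s}_A$, and $\overline{\mathfrak m}_A+\mathfrak n_0(h)=\overline{\mathfrak m}_A+\overline{\mathfrak t}$.

We show that a state exists, and that any state with $\mathfrak s_A\ne\mathfrak n$ leads to one with strictly larger $\mathfrak s_A$. This proves the proposition.

*Step 0: an initial state.* The centralizer $\mathfrak z$ of $h_0$ in $\mathfrak n$ is a proper $\mathfrak e$-stable subalgebra. Let $\mathfrak z^+$ be the smallest $\mathfrak e$-stable subalgebra containing the $p$-nilpotent elements of $\mathfrak z$. It is admissible, since characters kill $p$-nilpotent elements. By induction, some $A\in\mathcal S$ has $\mathfrak m_A=\mathfrak z^+$.

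By (F) we have $\mathfrak z=\mathfrak z^++\mathfrak t$, so $\mathfrak s_A=\mathfrak z$. Also $\nabla_Ah_0=0$. Hence $(A,\overline{\mathfrak n},h_0)$ is a state.

*Step 1: the new connection.* Let $(A,\mathfrak c,h)$ be a state with $\mathfrak s_A\neq\mathfrak n$. By (b) and (c), there is $i\ne0$ with $\mathfrak c_i\not\subset\overline{\mathfrak s}_A$. By (a) and Lemma 5.1, choose an $A$-horizontal $y\in\mathfrak c_i$ with $\mathfrak c_i\subset\overline{\operatorname{supp}y}$. Choose $A'$ as in (1), and write $\mathfrak m'=\mathfrak m_{A'}$ and $\mathfrak s'=\mathfrak s_{A'}$. Then $\mathfrak s'\supset\mathfrak s_A$, and (c) gives
$$\overline{\mathfrak m}'+\mathfrak n_0(h)=\overline{\mathfrak m}'+\overline{\mathfrak t}.\tag{3}$$

Since $\langle y^{[p]}\rangle\subset\mathfrak n_0(h)$, condition (1) shows that $y$ lies in the space (3). This space is defined over $k$, so it contains $\mathfrak c_i$. Both $\mathfrak c$ and $\overline{\mathfrak s}_A$ are $\operatorname{ad}h$-stable, so (b) gives $\mathfrak n_i(h)\subset\mathfrak c_i+\overline{\mathfrak s}_A$. Thus the space (3) contains $\mathfrak n_i(h)$.

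Consider the largest $\mathfrak n_0(h)$-stable subspace of (3). It contains $\overline{\mathfrak s}'$, and hence $\overline{\mathfrak t}$. It is a subalgebra by Lemma 6.1, so it is $\overline{\mathfrak t}$-stable. It therefore equals $\overline{\mathfrak s}'$. As $\mathfrak n_i(h)$ is $\mathfrak n_0(h)$-stable, we get $\mathfrak n_i(h)\subset\overline{\mathfrak s}'$. In particular,
$$y\in\overline{\mathfrak s}'\qquad\text{and}\qquad\mathfrak s'\supsetneq\mathfrak s_A .$$

*Step 2: the new subalgebra.* Let $Y=\operatorname{ad}y$, acting on $\mathfrak c$. For a large power $q$ of $p$, the Fitting decomposition is
$$\mathfrak c=\mathfrak c'\oplus\mathfrak c'',\qquad\mathfrak c'=\ker Y^q,\quad\mathfrak c''=\operatorname{im}Y^q .$$
Both summands are $\operatorname{ad}h$-stable. The summand $\mathfrak c'$ is the centralizer in $\mathfrak c$ of an iterated $p$-th power of $y$. So it is a subalgebra containing $h$ and $y$.

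The operator $Y$ maps $\mathfrak c''_j$ bijectively onto $\mathfrak c''_{j+i}$, and $i$ generates $\mathbb F_p$. Since $\overline{\mathfrak s}'$ contains $\mathfrak c''_0$ and $y$, it contains $\mathfrak c''$. Hence $\overline{\mathfrak n}=\mathfrak c'+\overline{\mathfrak s}'$, which is (b).

*Step 3: candidates for the new toral element.* Consider the algebraic group
$$\mathcal Z=\{(\lambda,z)\in\overline K\times\overline{\langle y^{[p]}\rangle}\;:\;z-z^{[p]}=\lambda^py^{[p]}\}.$$
The map $z\mapsto z-z^{[p]}$ is an étale isogeny. So the identity component $\mathcal Z^\circ$ is an irreducible curve mapping onto the $\lambda$-line.

For $(\lambda,z)\in\mathcal Z^\circ$, put
$$h'=h+\lambda y+z\in\mathfrak c'\cap\overline{\mathfrak s}' .$$
Since $[h,y]=iy$ with $i\in\mathbb F_p^\times$, Jacobson's formula gives $(h+\lambda y)^{[p]}=h+\lambda y+\lambda^py^{[p]}$. Also $z$ commutes with $h$ and $y$. Hence $h'$ is toral.

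The projector onto $\mathfrak n_0(h')$ is $1-(\operatorname{ad}h')^{p-1}$. Its rank on $\overline{\mathfrak n}/\overline{\mathfrak s}'$ is constant along $\mathcal Z^\circ$, and it is zero at the origin. So $\mathfrak n_0(h')\subset\overline{\mathfrak s}'$ at every point.

It follows that $\overline{\mathfrak m}'+\mathfrak n_0(h')\subset\overline{\mathfrak m}'+\overline{\mathfrak t}$. Equality is an open condition, and it holds at the origin by (3). So (c) holds for $A'$ and $h'$ at all but finitely many points of $\mathcal Z^\circ$.

*Step 4: horizontality.* Write $A'-A=\sum_jf_jy^{[p]^j}$ with $f_j\in K$. Taking the $\mathfrak n_i(h)$-component of (2) gives $\partial^{p-1}f_0=0$. So the equation $\partial\lambda=if_0$ has a solution in $K$, and its solutions form a coset of the infinite group $K^p$. Choose $(\lambda,z)\in\mathcal Z^\circ$ such that $\lambda$ is a solution and (c) holds.

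We now restrict all operators to $\mathfrak c'$. By (a) for the old state, $\mathfrak c'$ is defined over $K$ and stable under $\nabla_A$. Also $Y$ and $E=\operatorname{ad}h$ are defined over $K$ and commute with $\nabla_A$. So $\mathfrak c'$ is stable under
$$\nabla_{A'}=\nabla_A+\sum_jf_jY^{p^j}.$$

On $\mathfrak c'$, the operator $Y$ is nilpotent, and hence so is $\operatorname{ad}z$. The equation $\operatorname{ad}z-(\operatorname{ad}z)^p=(\lambda Y)^p$ therefore gives
$$\operatorname{ad}h'=E+\sum_{j\ge0}(\lambda Y)^{p^j}.$$
This operator is defined over $K$, although $h'$ itself need not be. Using $[E,Y]=iY$ and $[E,Y^{p^j}]=0$ for $j\geq1$, we obtain
$$[\nabla_{A'},\operatorname{ad}h']=(\partial\lambda-if_0)\,Y=0 .$$
So the eigenspaces of $\operatorname{ad}h'$ on $\mathfrak c'$ are defined over $K$ and are $\nabla_{A'}$-stable. Cartier descent gives (a). Thus $(A',\mathfrak c',h')$ is a state. ∎

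### 7.3. Removing the torus

Lemma 6.3 applies to every proper subalgebra of the form $\mathfrak m_A$. Indeed, the largest ideal of $\mathfrak n$ inside $\mathfrak m_A$ is $\mathfrak e$-stable, hence zero. The trace on $\mathfrak n/\mathfrak m_A$ is an $\mathfrak e$-invariant character of $\mathfrak m_A$, hence also zero.

Since $\mathfrak n$ has zero centre, it is not $p$-nilpotent. By Lemma 6.2 and Proposition 7.1, there are a torus $\mathfrak t_1$ and an element $A_1\in\mathcal S$ with $\mathfrak n=\mathfrak m_{A_1}+\mathfrak t_1$. If $\mathfrak m_{A_1}=\mathfrak n$, we are done.

Otherwise, Lemma 6.3 shows that $\dim\mathfrak t_1=\operatorname{codim}\mathfrak m_{A_1}$ and that $\mathfrak m_{A_1}$ is not $p$-nilpotent. By Lemma 6.2, $\mathfrak m_{A_1}$ contains a nonzero toral element centralized by $\mathfrak e$. Let $\mathfrak t_2$ be a maximal torus of $\mathfrak n$ containing it. Since $\mathfrak t_2$ meets $\mathfrak m_{A_1}$ nontrivially, Lemma 6.3(1) gives
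$$\dim\mathfrak t_2<\dim\mathfrak t_1.$$

Apply Proposition 7.1 again to get $A_2\in\mathcal S$ with $\mathfrak n=\mathfrak m_{A_2}+\mathfrak t_2$. If $\mathfrak m_{A_2}$ were proper, Lemma 6.3(1) would give
$$\dim\mathfrak t_1\le\operatorname{codim}\mathfrak m_{A_2}\le\dim\mathfrak t_2,$$
a contradiction. Hence $\mathfrak m_{A_2}=\mathfrak n$. This proves Theorem 5.3, and with it Theorem C. ∎

## References

- [BS] A. Borel, J.-P. Serre, *Théorèmes de finitude en cohomologie galoisienne*, Comment. Math. Helv. 39 (1964).
- [BSp] A. Borel, T. A. Springer, *Rationality properties of linear algebraic groups II*, Tôhoku Math. J. 20 (1968).
- [Br] M. Brion, *On extensions of algebraic groups with finite quotient*, Pacific J. Math. 279 (2015).
- [CGP] B. Conrad, O. Gabber, G. Prasad, *Pseudo-reductive groups*, 2nd ed., Cambridge, 2015.
- [dS] J. P. dos Santos, *Fundamental group schemes for stratified sheaves*, J. Algebra 317 (2007).
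- [FJ] G. Frey, M. Jarden, *Approximation theory and the rank of abelian varieties over large algebraic fields*, Proc. London Math. Soc. 28 (1974).
- [Gi] D. Gieseker, *Flat vector bundles and the fundamental group in non-zero characteristics*, Ann. Scuola Norm. Sup. Pisa 2 (1975).
- [Ha] D. Harbater, *Abhyankar's conjecture on Galois groups over curves*, Invent. Math. 117 (1994).
- [Ka] N. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).
- [Ma] A. Maurischat, *Infinitesimal group schemes as iterative differential Galois groups*, J. Pure Appl. Algebra 214 (2010); arXiv:0908.3772.
- [MP] B. H. Matzat, M. van der Put, *Iterative differential equations and the Abhyankar conjecture*, J. Reine Angew. Math. 557 (2003).
- [O1] S. Otabe, *On a purely inseparable analogue of the Abhyankar conjecture for affine curves*, Compos. Math. 154 (2018); arXiv:1705.05979.
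- [O2] S. Otabe, *An embedding problem for finite local torsors over twisted curves*, arXiv:1903.00726.
- [OTZ] S. Otabe, F. Tonini, L. Zhang, *A generalized Abhyankar's conjecture for simple Lie algebras in characteristic $p>5$*, arXiv:2003.03240.
- [P] M. van der Put, *Stratified bundles on curves and differential Galois groups in positive characteristic*, SIGMA 15 (2019), 071; arXiv:1812.02965.
- [Ra] M. Raynaud, *Revêtements de la droite affine en caractéristique $p>0$ et conjecture d'Abhyankar*, Invent. Math. 116 (1994).
- [Rö] A. Röscheisen (Maurischat), *Iterative connections and Abhyankar's conjecture*, thesis, Heidelberg, 2006.
- [Se] J.-P. Serre, *Construction de revêtements étales de la droite affine en caractéristique $p$*, C. R. Acad. Sci. Paris 311 (1990).
- [SF] H. Strade, R. Farnsteiner, *Modular Lie algebras and their representations*, Dekker, 1988.
- [W] D. J. Winter, *On the toral structure of Lie $p$-algebras*, Acta Math. 123 (1969).
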